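\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}

\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title{Holomorphic Legendrian embeddings of Stein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Stein manifold $X$ of dimension $n$ admits a proper holomorphic Legendrian embedding into $\C^{2n+1}$, with the standard contact structure, if and only if the symplectic vector bundle $TX\oplus T^*X$ is topologically trivial. This is always the case for $n\le3$. A proper injective holomorphic Legendrian map exists without any condition. These results solve a problem of Alarc\'on, Forstneri\v c and L\'opez. The embedding theorem follows from an Oka principle, with Runge approximation, for isotropic immersions of Stein manifolds of any dimension $m\le n$, which is a holomorphic counterpart of the Gromov--Lees theorem. As a consequence, every Stein manifold of dimension $m$ is a closed isotropic submanifold of $\C^{2n+1}$ for $n=\lfloor 5m/4\rfloor$, and this value is optimal for every $m$.
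\end{abstract}

\maketitle

\section{Introduction}

Let $x,y\in\C^n$ and $z\in\C$ be the coordinates on $\C^{2n+1}$. The standard contact form on $\C^{2n+1}$ and the standard symplectic form on $\C^{2n}$ are
\[
\alpha=dz+x\cdot dy=dz+\sum_{j=1}^n x_j\,dy_j,\qquad \omega=\sum_{j=1}^n dx_j\wedge dy_j .
\]
A holomorphic map $f=(x,y,z)\colon X\to\C^{2n+1}$ from a complex manifold of dimension $m$ is \emph{isotropic} if $f^*\alpha=0$. It is \emph{Legendrian} if moreover $m=n$, the largest dimension in which isotropic immersions exist. Isotropic maps from Riemann surfaces are customarily called Legendrian curves for every $n$.

Legendrian curves are well understood. Alarc\'on, Forstneri\v c and L\'opez \cite{AFL} proved a Runge theorem for them and embedded every open Riemann surface in $\C^3$ as a closed Legendrian curve. Forstneri\v c and L\'arusson \cite{FL1} determined the weak homotopy type of the space of immersed Legendrian curves. Svetina added jet interpolation \cite{Sv1} and constructed proper complete curves in convex domains of $\C^{2n+1}$ for $n\geq 2$ \cite{Sv2}.

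These results rely on the fact that a holomorphic $1$-form on a Riemann surface is closed, so that $x$ and $y$ are free up to period conditions. For $m\ge2$ they must solve the nonlinear system $\sum dx_j\wedge dy_j=0$, and much less is known. Alarc\'on and Forstneri\v c \cite{AF} proved a neighbourhood theorem for isotropic Stein submanifolds. Forstneri\v c and L\'arusson \cite{FL2} obtained isotropic embeddings into projectivised cotangent bundles $\mathbb P(T^*Z)$ in the range $2m\le\dim Z$. It was asked in \cite[Problem 1.7]{AFL} whether every Stein manifold of dimension $n>1$ admits a proper holomorphic Legendrian map, immersion or embedding into $\C^{2n+1}$. In this paper we answer all three questions.

\begin{thm}\label{thm:leg}
Suppose $X$ is a Stein manifold of dimension $n$. The following are equivalent.
\begin{enumerate}[label=\alph*)]
\item There is a proper holomorphic Legendrian embedding $X\to\C^{2n+1}$.
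\item There is a holomorphic Lagrangian immersion $X\to(\C^{2n},\omega)$.
\item The bundle $TX\oplus T^*X$, with its canonical symplectic form, is topologically trivial as a complex symplectic vector bundle.
\end{enumerate}
These conditions always hold if $n\le3$. For $n=4$ they hold if and only if $c_1(X)^2=2c_2(X)$ in $H^4(X;\Z)$. For every $n\ge4$ there is an $X$ for which they fail.
\end{thm}

The obstruction has a simple origin. If $f=(x,y,z)$ is an isotropic immersion, then
\[
Df:=d(x,y)\colon TX\to\C^{2n}
\]
maps each tangent space complex linearly and injectively onto an $\omega$-isotropic subspace. We call any continuous map $TX\to\C^{2n}$ with this property a \emph{formal isotropic immersion}. Let $\cL(X)$ be the space of holomorphic isotropic immersions $X\to\C^{2n+1}$ and $\cF(X)$ the space of formal ones, both with the compact-open topology. Theorem \ref{thm:leg} is a consequence of the following Oka principle, which is our main result.

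\begin{thm}\label{thm:main}
Suppose $X$ is a Stein manifold of dimension $m$, where $1\le m\le n$.
\begin{enumerate}[label=\Roman*)]
\item The map $D\colon\cL(X)\to\cF(X)$ is a weak homotopy equivalence.
\item Let $K\subset X$ be a compact $\cO(X)$-convex set, possibly empty, and let $U$ be an open neighbourhood of $K$. Let $f\in\cL(U)$ and $F\in\cF(X)$ be such that $Df$ is homotopic to $F|_U$ in $\cF(U)$. Then $f$ may be approximated uniformly on $K$ by proper holomorphic isotropic embeddings $\tilde f=(\tilde x,\tilde y,\tilde z)\colon X\to\C^{2n+1}$ with $D\tilde f$ homotopic to $F$. Moreover, the front $(\tilde y,\tilde z)$ and the Lagrange projection $(\tilde x,\tilde y)$ may both be made proper.
\end{enumerate}
\end{thm}

For $m=1$ the two parts go back to \cite{FL1} and \cite{AFL}. Part I) is the holomorphic counterpart of the classification of real Lagrangian and Legendrian immersions due to Gromov and Lees \cite{G1,Lees}. Part II) shows, for instance, that every Legendrian immersion from a neighbourhood of a compact convex set in $\C^n$ is a limit on that set of proper Legendrian embeddings of $\C^n$. The theorem also gives the optimal isotropic embedding dimension.

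\begin{cor}\label{cor:dim}
Every Stein manifold of dimension $m$ admits a proper holomorphic isotropic embedding into $\C^{2n+1}$ for $n=\lfloor 5m/4\rfloor$. For every $m$ there is a Stein manifold of dimension $m$ which admits no holomorphic isotropic immersion for any smaller $n$.
\end{cor}

For comparison, embedding into the Legendrian subspace $\{x=0,\,z=0\}$ by the theorem of Eliashberg, Gromov and Sch\"urmann \cite{EG,Sch} gives $n=\lfloor 3m/2\rfloor+1$ for $m\ge2$. If we do not ask for an immersion, the obstruction disappears.

\begin{thm}\label{thm:maps}
Every Stein manifold of dimension $n$ admits a proper injective holomorphic Legendrian map into $\C^{2n+1}$.
\end{thm}

Let us outline the proof for $m=n$. If $J$ is the Jacobian of $y$, one can add any multiple of $J^4$ to $z$ and correct $x$ so as to obtain a new Legendrian immersion. In Section \ref{sec:prelim} we show that finitely many such modifications, taken in different Darboux coordinates, generate all infinitesimal deformations. Section \ref{sec:main} turns this into a gluing lemma and a Runge theorem. The difficulty is that we have no control of a Runge approximant away from the set of approximation, and every modification raises its size to a power. We overcome this by an iteration whose order of convergence exceeds that power. Part I) of Theorem \ref{thm:main} follows in Section \ref{sec:oka}. In Section \ref{sec:proper} we obtain properness and injectivity from a larger supply of modifications, parametrised by the functions on a singular Stein space homeomorphic to $X$. The proofs are completed in Section \ref{sec:proofs}.

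Several ideas come from elsewhere. Functions whose differential is a combination of $dy_1,\dots,dy_n$ form the ramification module studied by Ishikawa \cite{Ish}; for multiples of $J^2$ in this context see Nishimura \cite{Nis}. Inverting a linearised equation by a differential operator and then iterating is the method of Nash and Gromov \cite[Section 2.3]{G1}. Our Runge argument is modelled on Anders\'en--Lempert theory \cite{AL}. The passage from gluing to an Oka principle is Cartan's induction over boxes, in the spirit of \cite{G2,Stu}. The use of almost proper maps is due to Bishop \cite{Bis}. For standard facts on Stein spaces we refer to \cite{For}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Throughout, $X$ is a Stein manifold of pure dimension $m\le n$, not necessarily connected, with a fixed complete Hermitian metric. We write $\|\cdot\|_{\nu,U}$ for the $\mathcal C^\nu$ norm on $U$, and $\mu(f)$ for the smallest singular value of $df$. We put $x'=(x_1,\dots,x_m)$ and $y'=(y_1,\dots,y_m)$.

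For holomorphic maps $f=(x,y,z)$ and $v=(v_x,v_y,v_z)$ into $\C^{2n+1}$ set
\[
\alpha_f(v)=v_z+x\cdot v_y,\qquad \ell_f(v)=d\bigl(\alpha_f(v)\bigr)+\omega(v,Df),
\]
where $\omega(v,Df)=v_x\cdot dy-v_y\cdot dx$. A direct computation gives
\begin{equation}\label{eq:expand}
(f+v)^*\alpha=f^*\alpha+\ell_f(v)+v_x\cdot dv_y .
\end{equation}

If $\sigma$ is a holomorphic symplectic automorphism of $\C^{2n}$, then $\sigma^*(x\cdot dy)-x\cdot dy=dG$ for a unique entire function $G$ with $G(0)=0$. The \emph{lift} $(x,y,z)\mapsto(\sigma(x,y),z-G(x,y))$ preserves $\alpha$ and depends continuously on $\sigma$. Let $\cG$ be the group generated by the lifts of polynomial symplectic automorphisms.

A \emph{polynomial differential operator} is an expression which is polynomial, with coefficients in $\cO(X)$, in its arguments and their iterated derivatives along holomorphic vector fields on $X$. It acts continuously on holomorphic maps on any open subset of $X$.

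A \emph{scale} is an increasing family of open sets $U_t\Subset X$, $t\in[0,1]$, such that $\dist(U_t,X\setminus U_{t'})\ge c\,(t'-t)$ for some $c>0$ and all $t<t'$. By the Cauchy estimates, each derivative costs a factor $\mathrm{const}/(t'-t)$ in passing from $U_{t'}$ to $U_t$.

\subsection{Modifications of isotropic immersions}
Let $\kappa$ be a wedge product of $m$ holomorphic vector fields on $X$, and let $f=(x,y,z)$ be holomorphic on an open set $U\subset X$. Put
\[
J=\kappa(dy_1,\dots,dy_m).
\]
Where $J\ne0$, the functions $y_1,\dots,y_m$ are local coordinates. Denote the corresponding partial derivatives by $\partial_1,\dots,\partial_m$. By Cramer's rule, $J\partial_i$ is the holomorphic vector field $\kappa(dy_1,\dots,\cdot\,,\dots,dy_m)$ with the $i$-th slot left open. For $\phi\in\cO(U)$ let $T_\phi f$ be obtained from $f$ by subtracting $g=\phi J^4$ from $z$ and adding
\begin{equation}\label{eq:elem}
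\partial_ig=J^3\,(J\partial_i)\phi+4\phi J^2\,(J\partial_i)J
\end{equation}
to $x_i$ for $i=1,\dots,m$. The right hand side is defined on all of $U$, and $\sum_i\partial_ig\,dy_i=dg$. Hence $(T_\phi f)^*\alpha=f^*\alpha$. If $f$ is an immersion, then so is $T_\phi f$. Indeed, where $J\neq0$ the unchanged map $y'$ is an immersion, and where $J=0$ the differential of $f$ is unchanged, because $T_\phi f-f$ is divisible by $J^2$.

An \emph{elementary modification} is an operator $f\mapsto\sigma^{-1}\circ T_\phi(\sigma\circ f)$ with $\sigma\in\cG$. Its function $J=J(f)$ is computed from $\sigma\circ f$. A \emph{modification} is a finite composition
\[
S_\phi=T^{(l)}_{\phi_l}\circ\dots\circ T^{(1)}_{\phi_1},\qquad \phi=(\phi_1,\dots,\phi_l),
\]
of elementary ones. It is a polynomial differential operator in $(f,\phi)$, we have $S_0f=f$, and
\[
S_\phi\bigl(\cL(U)\bigr)\subset\cL(U)\quad\text{for every open $U\subset X$ and every }\phi\in\cO(U)^l .
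\]
Let $L_f\phi=\sum_jL_f^{(j)}\phi_j$ be the derivative of $S_\phi f$ with respect to $\phi$ at $\phi=0$. This is a first order linear differential operator in $\phi$, and
\begin{equation}\label{eq:L}
\ell_f(L_f\phi)=0,\qquad \alpha_f(L_f\phi)=-\sum_jJ_j(f)^4\phi_j ,
\end{equation}
where $J_j$ belongs to $T^{(j)}$.

\begin{lm}\label{lm:growth}
Fix a modification $S$, a scale $U_t$ and $\nu\in\N$. Put
\[
M_t(f)=2+\sup_{U_t}\bigl(|f|+1/\mu(f)\bigr).
\]
There is $r\in\N$ with the following property. If $t<t'$, $f\in\cL(U_{t'})$, $\|\phi\|_{0,U_{t'}}\le1$ and $\Lambda=M_{t'}(f)/(t'-t)$, then
\[
M_t(S_\phi f)\le\Lambda^r,\qquad \|S_\phi f-f\|_{\nu,U_t}\le\Lambda^r\|\phi\|_{0,U_{t'}} .
\]
\end{lm}

\begin{proof}
Since $\Lambda\ge2$, constants can be absorbed into powers of $\Lambda$. The second inequality and the bound on $|S_\phi f|$ follow from the Cauchy estimates. It remains to bound $\mu(S_\phi f)$ from below by a power of $1/\Lambda$. Such bounds are stable under composition, after dividing $[t,t']$ into equal parts. They hold for the elements of $\cG$, which are polynomial maps with polynomial inverses. Thus it suffices to consider $T_\phi$.

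By \eqref{eq:elem} we have $|d(T_\phi f)-df|\le\Lambda^k|J|$ on $U_t$ for some fixed $k$. At points where $|J|\le\Lambda^{-k-2}$ this gives $\mu(T_\phi f)\ge\Lambda^{-1}-\Lambda^{-2}\geq\Lambda^{-2}$. At the other points we use $\mu(T_\phi f)\ge\mu(y')\ge \mathrm{const}\cdot|J|/|dy'|^{m-1}$.
\end{proof}

\subsection{Inverting the linearised problem}
By \eqref{eq:L}, modifications move $f$ freely in the direction transverse to the contact structure. The next lemma supplies the remaining directions. We combine three modifications so that the derivatives of the parameter cancel.

\begin{lm}\label{lm:three}
Suppose $q$ is an isotropic immersion near $p\in X$ and $\xi\in\C^{2n}\setminus\{0\}$ is $\omega$-orthogonal to $Dq(T_pX)$. There are elementary modifications $T^{(s)}$, $s\in\{-1,0,1\}$, and polynomial differential operators $c_s(f)$ and $e(f)$ such that for all isotropic $f$ and all functions $\phi$,
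\begin{equation}\label{eq:three}
\sum_sL^{(s)}_f\bigl(c_s(f)\phi\bigr)=\phi\,e(f),\qquad \alpha_f(e(f))=0,\qquad\omega(e(f),Df)=0 .
\end{equation}
Moreover, at the point $p$ we have $J_0(q)\ne0$, and the $(x,y)$-part of $e(q)$ is a nonzero multiple of $\xi$.
\end{lm}

\begin{proof}
Fix $\kappa$ with $\kappa(p)\ne0$. Let $\sigma\in\cG$, to be specified later, and write $\sigma\circ f=(x,y,z)$. All vectors below are expressed in these coordinates. Let $T^{(s)}$ be given by $\kappa$ and by the composition of $\sigma$ with the lift of the shear $y_1\mapsto y_1+sx_1$. In terms of the vector field $V=\kappa(\cdot\,,dy_2,\dots,dy_m)$, its function is $J_s=Vy_1+sVx_1$. Set
\[
c_s=(3s^2-2)\,J_s\prod_{s'\ne s}J_{s'}^4,\qquad u=\phi\,(J_{-1}J_0J_1)^4,\qquad g_s=c_s\phi J_s^4=(3s^2-2)J_su .
\]
Let $v$ be the sum on the left of \eqref{eq:three}. Since $\sum_sg_s=0$, \eqref{eq:L} shows that $\alpha_f(v)=0$ and $\omega(v,Df)=0$.

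We compute $v$ where $J_{-1}J_0J_1\ne0$. The $s$-th summand has $x_1$-component $Vg_s/J_s$, and hence $y_1$-component $-sVg_s/J_s$. Therefore
\[
v_{y_1}=-u\Bigl(\frac{VJ_1}{J_1}-\frac{VJ_{-1}}{J_{-1}}\Bigr)=-\frac{2u\Delta}{J_1J_{-1}},\qquad \Delta=Vy_1\cdot V^2x_1-Vx_1\cdot V^2y_1 .
\]
We also have $v_{y_i}=0$ for $i>1$ and $v_{x_i}=0$ for $i>m$. The equation $\omega(v,Df)=0$ now reads $\sum_{i\le m}v_{x_i}dy_i=v_{y_1}dx_1$, so
\[
v_{x_i}=v_{y_1}\,\partial_ix_1\quad(i\le m),\qquad v_z=-x_1v_{y_1}.
\]
Thus $v=\phi\,e(f)$, where $e(f)$ is defined as the value of $v$ for $\phi=1$. This identity extends by continuity to the closure of $\{J_{-1}J_0J_1\ne0\}$. Outside that closure both sides vanish.

It remains to choose $\sigma$. Put $E=Dq(T_pX)$ and take a Lagrangian subspace $E'$ containing $E$ and $\xi$. Choose a complement of $E$ in $E'$ which does not contain $\xi$. There are linear coordinates $y$ on $E'$ in which this complement is $\{y'=0\}$ and $\xi=\partial/\partial y_1$. Extend them to affine symplectic coordinates, centred at the $(x,y)$-part of $q(p)$, in which $E'=\{dx=0\}$. For $f=q$ we then have $dx=0$ and $J_s=J_0\ne0$ at $p$, so that $\Delta(p)=J_0V^2x_1(p)$. The symplectic shear $x_1\mapsto x_1+cy_1^2$ has identity differential at the origin and adds $2cJ_0(p)^2$ to $V^2x_1(p)$. For a suitable $c$ we get $\Delta(p)\ne0$, and the formulas for $v$ give the last assertion.
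\end{proof}

\begin{lm}\label{lm:inverse}
Suppose $W\subset X$ is a Stein open set, $U\Subset W$ is open and $\cK\subset\cL(W)$ is compact. There are a modification $S$, an integer $\nu\geq1$ and constants $\varepsilon_*,C>0$ with the following property. If $q\in\cK$, $U'\subset U$ is open, and $f\in\cL(U')$ satisfies $\|f-q\|_{\nu,U'}\le\varepsilon_*$, then there is a first order linear differential operator $Q_{q,f}$ on $U'$ such that
\begin{equation}\label{eq:inverse}
|v-L_fQ_{q,f}v|\le C\,|\ell_f(v)|\qquad\text{pointwise, for all local holomorphic maps }v .
\end{equation}
The coefficients of $Q_{q,f}$ are holomorphic and bounded by $C$. They depend continuously on $q$ and on $f$ in the $\mathcal C^\nu$ norm.
\end{lm}

\begin{proof}
A surjective homomorphism $H$ of holomorphic vector bundles on a Stein manifold has a holomorphic right inverse $R$, and $R(H'R)^{-1}$ is a right inverse of every $H'$ close to $H$. By a partition of unity in the parameter, a compact family of surjections therefore has a continuous family of right inverses over any relatively compact open set. We use this three times, shrinking $W$ around $\overline U$ as needed.

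By Lemma \ref{lm:three} and compactness, finitely many triples, with operators $e_1,\dots,e_k$, have the following properties on $W$ for every $q\in\cK$. The functions $J_j(q)$ have no common zero, and the $(x,y)$-parts $\bar e_i(q)$ of the $e_i(q)$ span the $\omega$-orthogonal of the image of $Dq$. Let $S$ be the composition of all members of these triples. Choose homomorphisms $\rho_q\colon T^*W\to W\times\C^{2n}$ with $\omega(\rho_q\theta,Dq)=\theta$. For $f=q$, the homomorphisms
\[
\phi\mapsto-\sum_jJ_j(f)^4\phi_j\in\C,\qquad (\lambda,\theta)\mapsto\sum_i\lambda_i\bar e_i(f)+\rho_q\theta\in\C^{2n}
\]
are surjective. Let $\nu$ bound the order of all the operators in $f$ that occur. If $\varepsilon_*$ is small, both homomorphisms have uniformly bounded holomorphic right inverses, continuous in $(q,f)$, for all $f$ as in the statement.

Given $v$, apply the first right inverse to $\alpha_f(v)$ to get $\phi$. By \eqref{eq:L}, $v_1=v-L_f\phi$ satisfies $\alpha_f(v_1)=0$. Apply the second one to the $(x,y)$-part of $v_1$ to get $(\lambda,\theta)$. By \eqref{eq:three} we have $\sum_i\lambda_ie_i(f)=L_f\psi$, where the components of $\psi$ are of the form $c_s(f)\lambda_i$. Set $Q_{q,f}v=\phi+\psi$.

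The remainder $v_2=v-L_fQ_{q,f}v$ satisfies $\alpha_f(v_2)=0$ and has $(x,y)$-part $\rho_q\theta$. Hence $|v_2|\le\mathrm{const}\cdot|\theta|$. Finally, $\ell_f(v)=\ell_f(v_2)=\omega(\rho_q\theta,Df)$, and this has norm at least $|\theta|/2$ if $\varepsilon_*$ is small.
\end{proof}

\subsection{Additive splitting}
A \emph{split pair} consists of scales $A_t$ and $B_t$, with $C_t=A_t\cap B_t$, together with linear operators
\[
H^\infty(C_{t'})\to H^\infty(A_t)\times H^\infty(B_t),\qquad u\mapsto(u^A,u^B)\qquad(t<t'),
\]
of norm at most $\mathrm{const}\cdot(t'-t)^{-m}$, such that $u=u^A+u^B$ on $C_t$. Any scale $C_t$ gives a \emph{trivial pair}, with $A_t=B_t=C_t$, $u^A=u$ and $u^B=0$.

\begin{lm}\label{lm:split}
Suppose $A,B\subset X$ are compact and $A\cup B$ is $\cO(X)$-convex. There is a split pair with $A\subset A_0$ and $B\subset B_0$ such that $A_1$, $B_1$, $C_1$ are relatively compact in given neighbourhoods of $A$, $B$, $A\cap B$. There is also a smooth function $\chi\colon X\to[0,1]$ which, for all $t$, equals $1$ near $A_t\setminus B_t$ and $0$ near $B_t\setminus A_t$.
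\end{lm}

\begin{proof}
Let $\gamma>0$ be small. Choose a smooth strongly plurisubharmonic exhaustion $\rho$ of $X$ such that $\rho<0$ on $A\cup B$ and $\dist(\cdot,A\cup B)<\gamma/2$ on $\{\rho\le1\}$. Put
\[
A_t=\{\rho<t,\ \dist(\cdot,A)<(1+t)\gamma\},
\]
and define $B_t$ in the same way. These are scales, and $A_t\cup B_t=\{\rho<t\}$. Take $\chi$ equal to $1$ where $\dist(\cdot,A)\le\gamma/2$ and supported where $\dist(\cdot,A)<\gamma$.

For $u\in H^\infty(C_{t'})$, the form $u\bar\partial\chi$ extends by zero to a $\bar\partial$-closed form on $\{\rho<t'\}$. Let $k$ be the solution of $\bar\partial k=u\bar\partial\chi$ of minimal $L^2$ norm. H\"ormander's estimate gives $\|k\|_{L^2}\le\mathrm{const}\cdot\|u\|_{0,C_{t'}}$ uniformly in $t'$. The functions $u^A=(1-\chi)u+k$ and $u^B=\chi u-k$ are holomorphic on $A_{t'}$ and $B_{t'}$. The mean value inequality gives the required bounds on $A_t$ and $B_t$.
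\end{proof}

\section{The main lemma}\label{sec:main}

The following lemma glues two isotropic immersions which are close on the overlap of their domains. It is essential that the required closeness $\varepsilon_0$ does not depend on their behaviour outside the overlap.

\begin{lm}\label{lm:main}
Suppose $(A_t,B_t)$ is a split pair, $W\subset X$ is a Stein open set with $C_1\Subset W$, and $\cK\subset\cL(W)$ is compact. For $\varepsilon>0$ put
\[
\cD_\varepsilon=\bigl\{(q,a,b)\in\cK\times\cL(A_1)\times\cL(B_1):\ \|a-q\|_{0,C_1}\le\varepsilon,\ \|b-q\|_{0,C_1}\le\varepsilon\bigr\}.
\]
There are $\varepsilon_0>0$, a modification $S$, and continuous maps $\phi_k\colon\cD_{\varepsilon_0}\to\cO(A_0)^l$ and $\psi_k\colon\cD_{\varepsilon_0}\to\cO(B_0)^l$, $k\ge0$, with the following properties.
\begin{enumerate}[label=\alph*)]
\item The limits
\[
a^\tau=\lim_{k\to\infty}S_{\tau\phi_k}\cdots S_{\tau\phi_0}a,\qquad b^\tau=\lim_{k\to\infty}S_{\tau\psi_k}\cdots S_{\tau\psi_0}b
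\]
exist uniformly on $A_0$ and $B_0$, uniformly in $\tau\in[0,1]$, and locally uniformly on $\cD_{\varepsilon_0}$. They belong to $\cL(A_0)$ and $\cL(B_0)$.
\item We have $a^1=b^1$ on $C_0$.
\item If $a=b$ on $C_1$, then all $\phi_k$ and $\psi_k$ vanish. If the pair is trivial, all $\psi_k$ vanish.
\item As $\varepsilon\to0$, the norms $\|a^\tau-q\|_{0,C_0}$ and $\|b^\tau-q\|_{0,C_0}$ tend to $0$ uniformly on $\cD_\varepsilon\times[0,1]$. So does $\|a^\tau-a\|_{1,A_0}$, provided $a$ stays in a fixed compact subset of $\cL(A_1)$.
\end{enumerate}
\end{lm}

\begin{proof}
Let $S$, $\nu$ and $\varepsilon_*$ be given by Lemma \ref{lm:inverse} for $U=C_1$. Choose $r$ so that Lemma \ref{lm:growth} holds for each of the scales $A_t$, $B_t$, $C_t$, and put $N=r+2$. We first show that a single application of $S$ raises the error to the power $N$.

\begin{claim}\label{cl:step}
There is $s\in\N$ with the following property. Let $0<\delta=t'-t\le1/2$ and $0<\eta\le\delta^s$. Suppose $q\in\cK$ and $a,b\in\cL(C_{t'})$ satisfy
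\[
\|a-q\|_{\nu,C_{t'}}\le\varepsilon_*,\qquad\|a-b\|_{0,C_{t'}}\le\eta^2 .
\]
Then there are $\phi\in\cO(A_t)^l$ and $\psi\in\cO(B_t)^l$, both bounded by $\eta$, such that
\[
\|S_\phi a-S_\psi b\|_{0,C_t}\le\eta^{2N}.
\]
They are independent of $\eta$, continuous in $(q,a,b)$, and zero if $a=b$. For a trivial pair, $\psi=0$.
\end{claim}

\begin{proof}[Proof of Claim]
Put $\gamma=\eta^2$. We write $O(\gamma^i)$ for a quantity bounded by $\delta^{-s'}\gamma^i$ on a member of the relevant scale, where $s'$ is independent of $q,a,b,t,t',\eta$. We shall use the Cauchy estimates and the splitting a bounded number of times. Each time we lower the index of the scale by a fixed small fraction of $\delta$, so that it stays above $t$.

Suppose that for some $i\ge1$ we have $\phi,\psi=O(\gamma)$ with
\[
E:=S_\psi b-S_\phi a=O(\gamma^i).
\]
For $i=1$ this holds with $\phi=\psi=0$. Let $u=Q_{q,a}E=O(\gamma^i)$, and put $\phi'=\phi+u^A$ and $\psi'=\psi-u^B$. Recall that $S$ is a polynomial differential operator, $a$ is bounded by a fixed constant, and $b=a+O(\gamma)$. Hence on the overlap
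\[
S_{\phi'}a-S_\phi a=L_au^A+O(\gamma^{i+1}),\qquad S_{\psi'}b-S_\psi b=-L_au^B+O(\gamma^{i+1}).
\]
The new error is therefore $E-L_aQ_{q,a}E+O(\gamma^{i+1})$.

Both $f=S_\phi a$ and $f+E$ are isotropic, so $\ell_f(E)=O(\gamma^{2i})$ by \eqref{eq:expand}. Since $f=a+O(\gamma)$, we get $\ell_a(E)=O(\gamma^{i+1})$. By \eqref{eq:inverse}, the new error is $O(\gamma^{i+1})$.

After $N$ such steps, $\phi$ and $\psi$ are bounded by $\delta^{-s}\eta^2$ and the error by $\delta^{-s}\eta^{2N+2}$, for some fixed $s$. This gives the estimates when $\eta\le\delta^s$. The other assertions are clear from the construction.
\end{proof}

Let $(q,a,b)\in\cD_\varepsilon$ with $\varepsilon\le\varepsilon_0$, and put
\[
t_k=2^{-k-1},\qquad\delta_k=2^{-k-3},\qquad\eta_0=\sqrt{2\varepsilon},\qquad\eta_k=\eta_0^{N^k}.
\]
Note that $t_{k+1}=t_k-2\delta_k$. If $\varepsilon_0$ is small, then $\eta_k\le\delta_k^s$ for all $k$.

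We need an a priori estimate. Let $U_t$ be any of the three scales, and let $f_0\in\cL(U_1)$. Suppose $f_{k+1}=S_{\theta_k}f_k$, where $\theta_k$ is bounded by $\eta_k$ on $U_{t_k-\delta_k}$. By Lemma \ref{lm:growth}, the numbers $\Lambda_k=M_{t_k}(f_k)/\delta_k$ satisfy $\Lambda_{k+1}\le2\Lambda_k^r/\delta_k\le\Lambda_k^{r+1}$. Consequently
\begin{equation}\label{eq:apriori}
\inf_{U_{t_k}}\mu(f_k)\ge\Lambda_0^{-(r+1)^k},\qquad\|f_{k+1}-f_k\|_{\nu,U_{t_{k+1}}}\le\Lambda_0^{-(r+1)^k}\beta_k,
\end{equation}
where
\[
\beta_k=\Lambda_0^{(r+1)^{k+1}}\eta_0^{N^k}.
\]
Since $N>r+1$ and $\eta_0<1$, the series $\sum\beta_k$ converges \emph{however large $\Lambda_0$ is}. For bounded $\Lambda_0$, its sum tends to $0$ with $\varepsilon$. Thus $f_k$ converges uniformly on $U_0$ to an isotropic map. Taking $k$ with $\sum_{j\ge k}\beta_j<1$, we see from \eqref{eq:apriori} that the limit is an immersion.

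Now let $a_0=a$ and $b_0=b$. We construct $\phi_k$ and $\psi_k$ inductively, setting $a_{k+1}=S_{\phi_k}a_k$ and $b_{k+1}=S_{\psi_k}b_k$, so that
\begin{equation}\label{eq:induct}
\|a_k-q\|_{\nu,C_{t_k}}\le\varepsilon_*,\qquad\|a_k-b_k\|_{0,C_{t_k}}\le\eta_k^2 .
\end{equation}
If $\varepsilon_0$ is small, the Cauchy estimates give $\|a-q\|_{\nu,C_{1/2}}\le\varepsilon_*/2$. They also bound the numbers $\Lambda_0$ of $a$ and $b$ on the scale $C_t$ in terms of $\cK$ alone. We decrease $\varepsilon_0$ so that $\sum\beta_k\le\varepsilon_*/2$ for this bound. Then \eqref{eq:induct} holds for $k=0$. Given \eqref{eq:induct} for $k$, let $\phi_k$ and $\psi_k$ be furnished by Claim \ref{cl:step} with $t'=t_k$, $\delta=\delta_k$ and $\eta=\eta_k$. The second inequality for $k+1$ is the conclusion of the claim. The first follows by summing \eqref{eq:apriori} on the scale $C_t$.

Finally, apply \eqref{eq:apriori} with $\theta_k=\tau\phi_k$ on the scale $A_t$, and with $\theta_k=\tau\psi_k$ on the scale $B_t$. In both cases $\Lambda_0$ is locally bounded on $\cD_{\varepsilon_0}$, which proves a). Property b) follows from \eqref{eq:induct}, and c) from the claim. Property d) follows from \eqref{eq:apriori}, since $\Lambda_0$ is bounded in each of the cases listed there.
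\end{proof}

For a trivial pair, $\tau\mapsto a^\tau$ is a path from $a$ to $b$ in $\cL(C_0)$. It depends continuously on the data and is constant if $a=b$. We call it the \emph{canonical path}. The trivial pair also yields a Runge theorem.

\begin{cor}\label{cor:runge}
Suppose $K\subset X$ is compact and $\cO(X)$-convex, and $K\subset W\subset Y\subset X$ with $W,Y$ open. Let $P_0\subset P$ be compact metric spaces. Let $b_\lambda\in\cL(Y)$ and $c_{\lambda,s}\in\cL(W)$, for $\lambda\in P$ and $s\in[0,1]$, be continuous families such that $c_{\lambda,s}=b_\lambda|_W$ for $(\lambda,s)$ in
\[
Z=(P\times\{0\})\cup(P_0\times[0,1]).
\]
Then there is a continuous family $b_{\lambda,s}\in\cL(Y)$ which equals $b_\lambda$ on $Z$ and approximates $c_{\lambda,s}$ on $K$ as closely as desired, uniformly in $(\lambda,s)$.
\end{cor}

\begin{proof}
Choose a smooth strongly plurisubharmonic exhaustion $\rho$ of $X$ with $K\subset\{\rho<0\}$ and $\{\rho<2\}\subset W$. Replace $W$ by $\{\rho<2\}$ and put $C_t=\{\rho<t\}$. Call a continuous family $P\times[0,1]\to\cL(C_0)$ \emph{attainable} if it is a limit of continuous families in $\cL(Y)$ which equal $b_\lambda$ on $Z$. Here convergence is uniform in the parameters and on compacts in $C_0$. Limits of attainable families are attainable.

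Let $\phi$ be a continuous family in $\cO(C_0)^l$ which vanishes on $Z$. Since $C_0$ is Runge in $X$, a partition of unity in the parameters shows that $\phi$ is a limit of continuous families in $\cO(X)^l$ which vanish on $Z$. A modification is continuous and preserves $\cL(Y)$. Hence $S_\phi$ maps attainable families to attainable families.

Put $c^i_{\lambda,s}=c_{\lambda,\min(s,i/j)}$ for $i=0,\dots,j$. The family $c^0$ is attainable. If $j$ is large, Lemma \ref{lm:main} applies to the trivial pair, the compact set $\cK=\{c_{\lambda,s}\}$ and the triples $(c^i,c^i,c^{i+1})$. It gives $c^{i+1}=\lim_k S_{\phi_k}\cdots S_{\phi_0}c^i$ on $C_0$, with all $\phi_k$ vanishing on $Z$. By induction, $c^j=c$ is attainable.
\end{proof}

\section{The Oka principle}\label{sec:oka}

For an open set $U\subset X$ consider the mapping path space
\[
\cE(U)=\{(f,H): f\in\cL(U),\ H\colon[0,1]\to\cF(U)\text{ a path},\ H(1)=Df\},
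\]
with the fibration $\pr\colon\cE(U)\to\cF(U)$ given by $\pr(f,H)=H(0)$. A \emph{problem} on $U$ consists of a cube $P=[0,1]^k$, $k\ge0$, a continuous map $P\to\cF(U)$, and a continuous lift of it to $\cE(U)$ over the boundary $bP$. A \emph{solution} is a continuous extension of this lift to $P$. By elementary homotopy theory, $D\colon\cL(U)\to\cF(U)$ is a weak homotopy equivalence if and only if every problem on $U$ has a solution.

We call a compact set $K\subset X$ \emph{good} if every problem on a neighbourhood of $K$ has a solution on some smaller neighbourhood.

\begin{lm}\label{lm:point}
Every point of $X$ is good.
\end{lm}

\begin{proof}
Let $U$ be a coordinate ball centred at $0$. Given $f=(w,z)\in\cL(U)$ with $w=(x,y)$, put $w_s(p)=w(0)+(w(sp)-w(0))/s$ for $0<s\le1$, and let $w_0$ be the limit as $s\to0$. Each $w_s$ is an immersion with $w_s^*\omega=0$. It lifts uniquely to an element of $\cL(U)$ with the value $f(0)$ at $0$. This is a deformation retraction of $\cL(U)$ onto the set of immersions with affine $w$. Hence $f\mapsto Df(0)$ is a homotopy equivalence onto the space of isotropic monomorphisms $T_0U\to\C^{2n}$. The same holds for evaluation at $0$ on $\cF(U)$. So $D$ is a homotopy equivalence over $U$.
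\end{proof}

\begin{lm}\label{lm:union}
Suppose $A,B\subset X$ are compact, the sets $A\cup B$ and $C=A\cap B$ are $\cO(X)$-convex, and $C$ is good. Assume that a problem near $A\cup B$ has a solution $(a,H^A)$ near $A$ and a solution $(b,H^B)$ near $B$. Then it has a solution near $A\cup B$ which approximates $(a,H^A)$ as closely as desired on a given compact set $A'\subset A\setminus B$.
\end{lm}

\begin{proof}
We suppress the parameter $\lambda\in P$. Since $C$ is good, we may solve a problem over the cube $P\times[0,1]$ to join $(b,H^B)$ to $(a,H^A)$ by a path of solutions $(c_s,H_s)$, $s\in[0,1]$, on a Stein neighbourhood $W$ of $C$. Let $\cK\subset\cL(W)$ be the compact set of all the maps $c_s$. Let $K\subset W$ be a compact $\cO(X)$-convex neighbourhood of $C$.

Use Lemma \ref{lm:split} to choose a split pair such that the two solutions are defined on $A_1$ and $B_1$, while $C_1\subset K$ and $B_1\cap A'=\emptyset$. Choose also a scale $C'_t$ with $C\subset C_0'$ and $C_1'\subset C_0$.

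Let $\varepsilon>0$ be small. Corollary \ref{cor:runge} gives a path $b_s\in\cL(B_1)$, $s\in[0,1]$, which starts at $b$ and is $\varepsilon$-close to $c_s$ on $C_1$. Apply Lemma \ref{lm:main} to $(c_1,a,b_1)$, and denote the two resulting paths by $a_s\in\cL(A_0)$ and $b_s\in\cL(B_0)$, $s\in[1,2]$. The maps $a_2$ and $b_2$ agree on $C_0$ and define an isotropic immersion $f$ near $A\cup B$. All these paths are constant for $\lambda\in bP$.

It remains to find the formal homotopy. On $C_0$ put $a_s=c_s$ for $s\in[0,1]$. By Lemma \ref{lm:main}\,d), for small $\varepsilon$ both $a_s$ and $b_s$ are close to $c_{\min(s,1)}$ on $C_0$ for all $s\in[0,2]$. Hence they are joined in $\cL(C_0')$ by the canonical path. This path is constant for $s=0$, for $s=2$, and for $\lambda\in bP$. Thus $(a_s)_{s\in[0,2]}$ and $(b_s)_{s\in[0,2]}$ are homotopic with fixed ends in $\cL(C_0')$. Consider the concatenated paths
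\[
G^A=H^A*(Da_s)_{s\in[1,2]}\ \text{ on }A_0,\qquad G^B=H^B*(Db_s)_{s\in[0,2]}\ \text{ on }B_0 .
\]
They lead from the given formal immersion to $Df$. On $C_0'$ we have homotopies with fixed ends
\[
G^B\simeq H^B*(Dc_s)_{s\in[0,1]}*(Da_s)_{s\in[1,2]}\simeq G^A,
\]
the second of which is provided by the family $H_s$. In all concatenations we let the appended paths occupy a fraction of the time equal to a small multiple of $\dist(\lambda,bP)$, or to a small constant if $bP=\emptyset$. This is continuous in $\lambda$, because the appended paths are constant over $bP$. It leaves the prescribed lift over $bP$ unchanged.

Now apply Lemma \ref{lm:split} again, with the neighbourhoods $A_0$, $B_0$ and $C_0'$. Insert the resulting function $\chi$ as the parameter of the homotopy from $G^B$ to $G^A$. This patches $G^A$ and $G^B$ into a path $G$ near $A\cup B$, and $(f,G)$ is a solution. On $A'$ it equals $(a_2,G^A)$. By Lemma \ref{lm:main}\,d), this is close to $(a,H^A)$ if $\varepsilon$ and the time fraction are small.
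\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}\,I)]
Embed $X$ as a closed submanifold of some $\C^k=\mathbb R^{2k}$. A \emph{box} is a product of $2k$ compact real intervals, some of which may be points. The intersection of $X$ with a box is $\cO(X)$-convex. We show by induction on the dimension of the box that it is good.

Dimension zero is Lemma \ref{lm:point}. Let $R=[s_0,s_1]\times R'$ with $s_0<s_1$, and consider a problem near $X\cap R$. By the inductive hypothesis, it has a solution near each slice $X\cap(\{s\}\times R')$. By compactness, we can divide $[s_0,s_1]$ into finitely many intervals $I$ such that it has a solution near each $X\cap(I\times R')$. Consecutive pieces meet in a slice, which is good. Lemma \ref{lm:union} joins the solutions one after another. This closes the induction.

Now consider a problem on $X$, and put $K_j=X\cap[-j,j]^{2k}$. The problem has a solution near $K_1$. The cube $[-j-1,j+1]^{2k}$ is obtained from $[-j,j]^{2k}$ by $4k$ successive attachments of a box along a whole face. By Lemma \ref{lm:union}, any solution near $K_j$ can therefore be approximated on $K_{j-1}$ by solutions near $K_{j+1}$. If the approximations are close enough, these solutions converge uniformly on compacts in $X$, and the limiting bundle maps are still injective. The limit is a solution on $X$.
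\end{proof}

\section{Almost proper projections and proper embeddings}\label{sec:proper}

We deform a given isotropic immersion in three steps. First we make the fibres of $x'$ discrete. Keeping $x$ fixed, we then make $y'$ almost proper. Keeping $y$ fixed, we finally make the map proper and injective.

\subsection{Projections with discrete fibres}

\begin{lm}\label{lm:discrete}
Every $f\in\cL(X)$ may be approximated uniformly on compacts by maps in the same path component of $\cL(X)$ whose component $x'\colon X\to\C^m$ has discrete fibres.
\end{lm}

\begin{proof}
Let $w$ be the $(x,y)$-part of $f$, and let $\mathcal A$ be the group of holomorphic symplectic automorphisms of $\C^{2n}$. It is completely metrisable, by locally uniform convergence of maps and of their inverses. It is path connected, since the rescaling used in Lemma \ref{lm:point} joins each element to an affine one. By passing to lifts, it suffices to show that $x'\circ\sigma\circ w$ has discrete fibres for a dense set of $\sigma\in\mathcal A$.

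Let $\Omega\subset X^{m+1}$ be the open set of tuples $(p_0,\dots,p_m)$ with pairwise distinct images under $w$. Call such a tuple \emph{bad} for $\sigma$ if all $p_i$ are critical points of $x'\circ\sigma\circ w$ and lie in one fibre. A fibre of positive dimension contains a smooth curve. This curve consists of critical points and $w$ is nonconstant on it, so it contains a bad tuple. For a compact set $\Omega'\subset\Omega$, the set of $\sigma$ with no bad tuple in $\Omega'$ is open. By Baire's theorem it suffices to show that it is dense. Replacing $w$ by $\sigma\circ w$, we only need to approximate the identity.

Polynomials of degree at most $3m+2$ have arbitrary $2$-jets at any $m+1$ distinct points. They are spanned by powers of linear forms, whose Hamiltonian flows are shears. Let $\sigma_\zeta$, $\zeta\in\C^k$, be the composition of the flows of a spanning set, taken for the times $\zeta_1,\dots,\zeta_k$. Consider the bundle over $\Omega$ with fibres
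\[
\prod_{i=0}^m\bigl(\C^{2n}\times\{\text{isotropic monomorphisms }T_{p_i}X\to\C^{2n}\}\bigr).
\]
The $1$-jets of $\sigma_\zeta\circ w$ define a holomorphic map from $\C^k\times\Omega$ to its total space. Since $Sp(2n,\C)$ acts transitively on isotropic $m$-frames, this map is a submersion near $\{0\}\times\Omega'$. Badness defines an analytic subset of the total space of codimension $m^2+(m+1)=\dim\Omega+1$. Near $\{0\}\times\Omega'$, its preimage thus has dimension less than $k$. Hence for almost every small $\zeta$ there is no bad tuple in $\Omega'$.
\end{proof}

\subsection{The Stein space of generating functions}
Let $h\colon X\to\C^m$ be a holomorphic map with discrete fibres. Its critical set is nowhere dense, so $\partial_i=\partial/\partial h_i$ are meromorphic vector fields on $X$. Write $\nabla g=(\partial_1g,\dots,\partial_mg)$. We use a second order version of the ramification module \cite{Ish}, namely the sheaf of rings
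\[
\cR=\{g\in\cO_X:\ \partial_ig\text{ and }\partial_j\partial_ig\text{ are holomorphic for all }i,j\}.
\]
It contains all holomorphic functions of $h$. If $J$ is a local Jacobian of $h$, then $J\partial_i$ is holomorphic, and multiplication by $J$ is injective with closed range. Therefore $\cR(U)$ is closed in $\cO(U)$, and $\nabla\colon\cR(U)\to\cO(U)^m$ is continuous.

Suppose $f$ is an isotropic map with $y'=h$, and let $g\in\cR(X)$. Let $f[g]$ be obtained from $f$ by adding $\nabla g$ to $x'$ and subtracting $g$ from $z$. This map is isotropic. Both $dg$ and $d(\partial_ig)=\sum_j\partial_j\partial_ig\,dh_j$ vanish on $\ker dh$ at every point, so $f[g]$ and $f$ have the same differential on $\ker dh$. Consequently
\begin{equation}\label{eq:fg}
\text{if $f\in\cL(X)$, then $f[sg]$, $s\in[0,1]$, is a path in $\cL(X)$.}
\end{equation}

\begin{lm}\label{lm:stein}
The ringed space $(X,\cR)$ is a reduced Stein space.
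\end{lm}

\begin{proof}
Every point has a coordinate neighbourhood $U$ such that $h\colon U\to V$ is a finite map onto an open set $V\subset\C^m$. For such a map $h_*$ is exact and preserves coherence. Let $\cR_1$ be the sheaf of all $g$ with $\nabla g$ holomorphic. It is the kernel of
\[
\cO_U\to(\cO_U/J\cO_U)^m,\qquad g\mapsto J\nabla g .
\]
In turn, $\cR$ is the kernel of $\nabla\colon\cR_1\to(\cO_U/\cR_1)^m$. By the Leibniz rule, both maps are $h^{-1}\cO_V$-linear. Hence $h_*\cR_1$ and $h_*\cR$ are coherent sheaves of $\cO_V$-algebras.

Let $U'\to V$ be the analytic spectrum of $h_*\cR$, that is, the finite $V$-space whose structure sheaf has direct image $h_*\cR$; see \cite[Chapter 1]{Fis}. The inclusion $h_*\cR\subset h_*\cO_U$ induces a finite map $U\to U'$. The stalk of $h_*\cR$ at $v\in V$ is the product of the rings $\cR_p$ over $p\in h^{-1}(v)$. Each $\cR_p$ is local, since $1/g\in\cR_p$ whenever $g\in\cR_p$ and $g(p)\ne0$. So the points of $U'$ over $v$ correspond to the points $p\in h^{-1}(v)$, and their local rings are the $\cR_p$. Thus $U\to U'$ is a finite bijection, hence a homeomorphism, and it identifies $\cO_{U'}$ with $\cR|_U$.

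This shows that $(X,\cR)$ is a reduced complex space. The identity map $X\to(X,\cR)$ is finite, and it is biholomorphic off the critical set of $h$. It is therefore the normalisation. By Narasimhan's theorem \cite{Nar}, a reduced complex space whose normalisation is Stein is itself Stein.
\end{proof}

In particular, $\cR(X)$ separates points, the $\cR(X)$-hull of a compact set is compact, and the Oka--Weil theorem holds for sections of $\cR$. The next lemma is an elementary form of quantitative transversality (compare \cite{Don}), in which polynomial losses are harmless.

\begin{lm}\label{lm:gradient}
For every compact set $K\subset X$ there are an open set $\Omega$ with $K\subset\Omega\Subset X$ and functions $g_k\in\cR(X)$ such that
\[
\max_K\bigl(|g_k|+|\nabla g_k|\bigr)\to0,\qquad\min_{b\Omega}|\nabla g_k|\to\infty\qquad(k\to\infty).
\]
\end{lm}

\begin{proof}
Let $\Omega\Subset X$ be a smoothly bounded neighbourhood of the $\cR(X)$-hull of $K$. Choose finitely many $u_j\in\cR(X)$ with $|u_j|\le1/2$ on $K$ and $M:=\max_j|u_j|\ge2$ on $b\Omega$. Put $h_0=1$. For $c=(c_{ij})$ in the unit ball consider
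\[
g_{k,c}=\sum_{i=0}^m\sum_jc_{ij}h_iu_j^k .
\]
On $K$, these functions and their gradients are bounded by $\mathrm{const}\cdot k2^{-k}$. For $p\in b\Omega$ define a linear map with values in $\C^m$ by
\[
\Gamma_pc=M(p)^{-k}\,\nabla g_{k,c}(p).
\]
All constants below are independent of $k$, $p$ and $c$.

Take $j$ with $|u_j(p)|=M(p)$. The gradient of $(h_i-h_i(p))u_j^k$ at $p$ is $u_j(p)^k$ times the $i$-th basis vector. Hence $\Gamma_p$ has a right inverse of bounded norm. It follows that the set $\{|c|\le1:|\Gamma_pc|\le\tau\}$ has volume at most $\mathrm{const}\cdot\tau^{2m}$ for every $\tau>0$.

The functions $u_j/M$ are Lipschitz on $b\Omega$ and bounded by $1$. So $p\mapsto\Gamma_pc$ has Lipschitz constant at most $Ck^2$ for $|c|\le1$. Put $\eta=k^{-4m-1}$. Since $b\Omega$ has real dimension $2m-1$, it contains an $\eta$-dense set of at most $\mathrm{const}\cdot\eta^{1-2m}$ points. The set of $c$ with $|\Gamma_pc|\le2Ck^2\eta$ at one of these points has volume at most
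\[
\mathrm{const}\cdot\eta^{1-2m}(k^2\eta)^{2m}=\mathrm{const}/k .
\]
For large $k$, choose $c$ in the unit ball outside this set and put $g_k=g_{k,c}$. Then $|\nabla g_k|\ge Ck^2\eta\,2^k$ on all of $b\Omega$, and this bound tends to infinity.
\end{proof}

\subsection{Properness and injectivity}

\begin{thm}\label{thm:proper}
Suppose $f\colon X\to\C^{2n+1}$ is a holomorphic isotropic map whose component $x'$ has discrete fibres. Then $f$ may be approximated uniformly on compacts by injective holomorphic isotropic maps $\tilde f=(\tilde x,\tilde y,\tilde z)$ such that both $(\tilde y',\tilde z)$ and $(\tilde y',\tilde x_1)$ are proper maps $X\to\C^{m+1}$. If $f\in\cL(X)$, then $\tilde f$ may be chosen in the same path component of $\cL(X)$.
\end{thm}

\begin{proof}
Fix a compact set $K\subset X$.

\smallskip\noindent
\emph{Step 1: an almost proper projection.} The automorphism $\sigma(x,y,z)=(-y,x,z+x\cdot y)$ preserves $\alpha$. The $y'$-component of $f_0=\sigma^{-1}\circ f$ has discrete fibres; let $\cR$ be its sheaf. By Lemma \ref{lm:gradient}, we can inductively choose an exhaustion $\Omega_0\Subset\Omega_1\Subset\cdots$ of $X$ by relatively compact open sets with $K\subset\Omega_0$, and functions $g_j\in\cR(X)$, $j\ge1$, such that
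\begin{itemize}
\item $|g_j|+|\nabla g_j|<2^{-j}\varepsilon$ on $\overline\Omega_{j-1}$, where $\varepsilon\in(0,1)$ is as small as we like, and
\item the $x'$-component of $f_0[g_1+\dots+g_j]$ has norm greater than $j+1$ on $b\Omega_j$.
\end{itemize}
Then $g=\sum g_j$ belongs to $\cR(X)$, and $\sigma\circ f_0[g]$ approximates $f$ on $K$. We rename this map $f$. Its component $h=y'$ satisfies
\begin{equation}\label{eq:almost}
|h|>j\quad\text{on }b\Omega_j,\qquad j=1,2,\dots
\end{equation}
The connected components of the fibres of $h$ are therefore compact, and hence are points. From now on, $\cR$ is the sheaf of this map $h$.

\smallskip\noindent
\emph{Step 2: separating points.} The analytic set $Z=\{(p,p'):p\ne p',\ h(p)=h(p')\}$ has dimension at most $m$. Let $Z'\subset Z$ be compact, and let $f_1$ be any isotropic map with $y'=h$. We claim that there are arbitrarily small $g\in\cR(X)$ such that $f_1[g](p)\ne f_1[g](p')$ for all $(p,p')\in Z'$.

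Given $(p,p')\in Z$, take $u\in\cR(X)$ with $u(p)=1$ and $u(p')=0$. The function $\chi=3u^2-2u^3$ has the same values at these points, and $\nabla\chi$ vanishes at both. Using $\chi,\chi h_1,\dots,\chi h_m$, we see that the linear map
\[
\cR(X)\ni g\mapsto(\nabla g,g)(p)-(\nabla g,g)(p')\in\C^{m+1}
\]
is surjective. By compactness, there is a finite dimensional subspace $E\subset\cR(X)$ on which it is surjective for all pairs in a neighbourhood of $Z'$ in $Z$. Over that neighbourhood, the triples $(g,p,p')$ with $g\in E$ and $f_1[g](p)=f_1[g](p')$ form an analytic set of dimension at most $\dim E+m-(m+1)$. Thus almost every $g\in E$ has the required property.

\smallskip\noindent
\emph{Step 3: the induction.} By \eqref{eq:almost}, the sets
\[
P_j=\Omega_j\cap\{|h|\le j\},\qquad E_j=(\Omega_{j+1}\setminus\Omega_j)\cap\{|h|\le j\}
\]
are compact and disjoint, and both lie in $P_{j+1}$. Every compact subset of $X$ lies in some $P_j$. Fix $j_0$ with $K\subset P_{j_0}$.

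The set $P_j\cup E_j$ is $\cR(X)$-convex. Indeed, its hull lies in $\{|h|\le j\}$, so the set is open and closed in its hull. The Oka--Weil theorem, applied to the function which is $0$ near the set and $1$ near the rest of the hull, shows that the rest is empty.

Put $f_{j_0}=f$. We construct $f_{j+1}=f_j[g_j]$ inductively, with new functions $g_j\in\cR(X)$. By the Oka--Weil theorem, choose $g_j$ close to $0$ near $P_j$ and close to $c_j(h_1+j+1)$ near $E_j$, where $c_j$ is a large constant. On $E_j$ we have $|h_1+j+1|\ge1$, and $\partial_1g_j$ is close to $c_j$. Hence the components of $f_{j+1}$ can be made to satisfy
\[
|x_1|>j+1\quad\text{and}\quad|z|>j+1\qquad\text{on }E_j .
\]
By Step 2, after a small change of $g_j$ the map $f_{j+1}$ also separates all pairs in the compact set
\[
Z_j=\{(p,p')\in Z:\ p,p'\in P_{j+1},\ \dist(p,p')\ge1/j\}.
\]

At each stage, $g_j$ and $\nabla g_j$ can be made arbitrarily small on $P_j$. We may therefore arrange that $g=\sum_{j\ge j_0}g_j$ converges in $\cR(X)$, and that $\tilde f=f[g]$ is close to $f$ on $K$, separates the pairs in every $Z_j$, and satisfies $|\tilde x_1|>j$ and $|\tilde z|>j$ on every $E_j$. Since $\tilde y'=h$ and $\bigcup_j Z_j=Z$, the map $\tilde f$ is injective. At each point of $\Omega_{j+1}\setminus\Omega_j$, $j\ge j_0$, either $|\tilde y'|>j$, or both $|\tilde x_1|>j$ and $|\tilde z|>j$. This gives properness. The last assertion follows from \eqref{eq:fg}, applied in Steps 1 and 3.
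\end{proof}

\section{Proofs of main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}\,II)]
By part I) there is $f_0\in\cL(X)$ with $Df_0$ homotopic to $F$. Let $W\subset U$ be a Stein neighbourhood of $K$. Part I), applied to $W$, shows that $f_0|_W$ and $f|_W$ are joined by a path in $\cL(W)$. By Corollary \ref{cor:runge}, $f$ can be approximated on $K$ by maps in the path component of $f_0$ in $\cL(X)$. Now apply Lemma \ref{lm:discrete} and Theorem \ref{thm:proper}. The resulting proper injective immersion is an embedding.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:maps}]
A holomorphic embedding $\iota\colon X\to\C^k$ gives an isotropic immersion $(0,\iota,0)$ into $\C^{2k+1}$. Applying Lemma \ref{lm:discrete} to it, we obtain a holomorphic map $h\colon X\to\C^n$ with discrete fibres. Now apply Theorem \ref{thm:proper} to the isotropic map $(h,0,0)\colon X\to\C^{2n+1}$.
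\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dim}]
The elements of $\cF(X)$ are the sections of a bundle whose fibre is the space of isotropic $m$-frames in $\C^{2n}$. By the Gram--Schmidt process, this fibre deformation retracts onto the quaternionic Stiefel manifold $Sp(n)/Sp(n-m)$, which is $(4(n-m)+2)$-connected. A Stein manifold of dimension $m$ has the homotopy type of a CW complex of dimension at most $m$. Hence a section exists if $4(n-m)+2\ge m-1$, that is, if $n\ge m+\lfloor m/4\rfloor$. Theorem \ref{thm:main}\,II) with $K=U=\emptyset$ gives the embedding.

For optimality we use a product construction, as Forster \cite{Fst} did for ordinary embeddings. Let $Y$ be the complement of the incidence divisor in $\mathbb P^2\times(\mathbb P^2)^*$. This is an affine fourfold. It fibres over $\mathbb P^2$ with fibre $\C^2$, so $H^*(Y;\Z)=\Z[a]/(a^3)$. The two hyperplane classes restrict to $a$ and $-a$, because $\cO(1,1)$ is trivial on $Y$. Thus
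\[
c(TY)=(1+a)^3(1-a)^3=1-3a^2,\qquad c(TY\oplus T^*Y)=1-6a^2 .
\]
Put $k=\lfloor m/4\rfloor$ and $X=Y^k\times\C^{m-4k}$. Suppose that $\cF(X)\ne\emptyset$, so that $TX$ is an isotropic subbundle of $X\times\C^{2n}$. Let $TX^\omega$ be its $\omega$-orthogonal. The quotient of $X\times\C^{2n}$ by $TX^\omega$ is $T^*X$. Hence the bundle $TX^\omega/TX$, of rank $2(n-m)$, has total Chern class
\[
c(TX\oplus T^*X)^{-1}=\prod_{i=1}^k(1+6a_i^2).
\]
Its class $c_{2k}$ is nonzero, so $n-m\ge k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:leg}]
The Lagrange projection of a Legendrian immersion is a Lagrangian immersion, so a) implies b). A Lagrangian immersion identifies $TX$ with a Lagrangian subbundle of $X\times\C^{2n}$. Its Hermitian orthogonal complement is again Lagrangian, and $\omega$ identifies it with $T^*X$. So b) implies c). A symplectic trivialisation of $TX\oplus T^*X$ restricts on $TX$ to an element of $\cF(X)$. So c) implies a) by Theorem \ref{thm:main}\,II).

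We have $\lfloor5n/4\rfloor=n$ exactly when $n\le3$. The assertions for $n\le3$ and for $n\ge4$ thus follow from Corollary \ref{cor:dim}. Finally, the space $BSp(4)$ is $3$-connected, and $c_2$ identifies its fourth homotopy group with $\Z$. Hence a complex symplectic bundle of rank $8$ over a CW complex of dimension at most $4$ is trivial if and only if its class $c_2$ vanishes. Since $c_2(TX\oplus T^*X)=2c_2(X)-c_1(X)^2$, this settles the case $n=4$.
\end{proof}

\end{document}
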